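\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{problem}[1]{\begin{quote}\textbf{#1:} }{\end{quote}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\threesum}{\textsc{3sum}}

\begin{document}

\title{Some 3SUM-Hard Problems Need Algebraic Decision Trees\\
of Quadratic Depth, or Far More}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Many polynomial-time geometric problems are believed to require quadratic time or more, but the classical lower bounds for algebraic decision trees stop at $\Omega(n\log n)$. The usual substitute, \threesum-hardness, no longer gives evidence for a quadratic bound, because \threesum\ has decision trees of near-linear depth and truly subquadratic algorithms.

We prove unconditional lower bounds with arbitrarily large exponents for algebraic decision trees of any fixed degree. The trees may be randomized, and each test may involve the entire input. Deciding whether some $d+1$ of $n$ points in $\R^d$ lie on a hyperplane requires depth $\Omega(n^{c})$, where $c=2^{\Omega(\sqrt{\log d})}$ for large $d$. Deciding whether $K$ dihedral rotations by $\pi$ can make a chain in $\R^3$ self-intersect requires depth $\Omega(n^c)$, where $c\to\infty$ with $K$. In the plane, maximizing the overlap of two orthogonal polygons under translation requires depth $\Omega(n^2)$, which is tight up to a factor of $\log^2 n$.
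\end{abstract}

\section{Introduction}

Monte Carlo simulations of polymers repeatedly ask whether a proposed move makes a polygonal chain hit itself. The basic move, a \emph{dihedral rotation}, turns the part of the chain beyond some edge about the line through that edge. Soss, Erickson, and Overmars~\cite{SEO} argued that testing many such moves is expensive even after preprocessing. Like many hardness results since the work of Gajentaan and Overmars~\cite{GO}, theirs are reductions from \threesum, the problem of finding three input numbers that add up to zero. As they observed, no bound beyond $\Omega(n\log n)$ was known for any problem of this kind in a general model of computation. In this paper we prove such bounds for algebraic decision trees.

An \emph{algebraic decision tree of degree $D$}~\cite{SY} is a finite ternary tree. Each internal node branches on the sign of a real polynomial of degree at most $D$ in the input coordinates, and each leaf answers yes or no. The coefficients and the number of variables in a test are unrestricted, and every input size has its own tree. A \emph{randomized} tree is a distribution over finitely many trees that is correct with probability at least $2/3$ on every input. All our lower bounds apply to randomized trees.

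The standard lower bound, due to Ben-Or~\cite{BenOr}, counts connected components. If the answer is determined by the signs of polynomially many polynomials of bounded degree, then there are only $n^{O(n)}$ components, and counting cannot give more than $n\log n$. In fact, Grigoriev~\cite{Grig} showed that every such problem has trees of depth $O(n\log n)$ when the degree is unrestricted. Larger bounds are known for special kinds of tests. Erickson and Seidel~\cite{ES,Ehull} proved that detecting affine degeneracy in $\R^d$ takes $\Omega(n^d)$ orientation tests. Erickson~\cite{Elin} proved that \threesum\ takes $\Omega(n^2)$ linear tests on three variables, and Ailon and Chazelle~\cite{AC} extended his method to slightly wider tests.

These restricted bounds can be misleading. After a breakthrough by Gr{\o}nlund and Pettie~\cite{GP}, Kane, Lovett, and Moran~\cite{KLM} solved $k$\textsc{sum} with $O(n\log^2n)$ linear tests for every fixed $k$. Alman and Vassilevska Williams~\cite{AVW} recently presented a truly subquadratic algorithm for \threesum. Fischer~\cite{Fischer} has recovered many geometric lower bounds from a different hypothesis. However, to our knowledge no published result rules out near-linear trees of constant degree for \emph{all} problems of the type above. We rule them out for the following problems.

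\begin{problem}{Polygon Overlap}
Given two simple orthogonal polygons with at most $n$ vertices and a number $\theta$, can one polygon be translated so that their intersection has area at least $\theta$?
\end{problem}

\begin{problem}{Affine Degeneracy}
Given $n$ points in $\R^d$, do some $d+1$ of them lie on a hyperplane?
\end{problem}

\begin{problem}{$K$-Flip Collision}
A \emph{flip} is a dihedral rotation by $\pi$. Given a simple chain of $n$ edges in $\R^3$, is there a set of at most $K$ edges whose flips produce a self-intersecting chain?
\end{problem}

The first problem includes containment of orthogonal polygons, so it is \threesum-hard~\cite{BH}; it can be solved in near-cubic time~\cite{ABB}. The second is \threesum-hard already in the plane~\cite{GO} and can be solved in $O(n^d)$ time~\cite{EOS}. The third examines only the final position of the chain, as the pivot algorithm does~\cite{MS}. The construction of Soss, Erickson, and Overmars shows that it is \threesum-hard for $K=1$. For fixed $d$ and $K$, all three problems have trees of constant degree and polynomial depth.

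In Section~\ref{sec:masked}, we describe our adversary. Its inputs determine a large array of numbers, any one of which can be changed in a way that almost no low-degree test notices.

In Section~\ref{sec:overlap}, we show that polygon overlap requires depth $\Omega(n^2)$ for every fixed degree, and that depth $O(n^2\log^2n)$ suffices. We also obtain a quadratic bound for Hopcroft's problem when the dimension is more than twice the degree.

In Section~\ref{sec:affine}, we prove our main result. For every $c$ there is a dimension $d$ in which affine degeneracy requires depth $\Omega(n^c)$. The dimension does not depend on the degree of the tree, which may even be a small power of $n$. In Section~\ref{sec:chain}, we prove the same statement for $K$-flip collision, with $K$ in place of $d$.

Our values of $d$ and $K$ are large. We do not settle the complexity of finding three collinear points, or the two conjectures of~\cite{SEO} about single rotations. Our bounds also do not apply to algebraic computation trees, which can build tests of high degree, or to inputs of bounded precision.

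\section{Masked systems}
\label{sec:masked}

In this section, we isolate the algebraic structure that the adversary needs. Fix integers $k\ge1$ and $m\ge D\ge1$, and write $[m]=\{1,\dots,m\}$. We consider variables $y\in\R^N$ that are partitioned into \emph{blocks} $y_{i,b}$, one for each $i\in[k]$ and $b\in[m]$. A \emph{box} is a set $A=A_1\times\dots\times A_k\subseteq[m]^k$ with $|A_i|=D$ for all $i$. The blocks of $A$ are the blocks $y_{i,b}$ with $b\in A_i$. For $z=(z_1,\dots,z_k)\in(\R^m)^k$, let ${\otimes}z$ be the array whose entry at $a\in[m]^k$ is $\prod_i z_i(a_i)$.

A \emph{masked system} with parameters $(k,m,D)$ consists of polynomials $F_a(y)$, one for each $a\in[m]^k$, and a polynomial map $E(z,\rho)\in\R^N$. Here $\rho$ is a vector of auxiliary real parameters, called the \emph{key}. We require four properties.
\begin{enumerate}
\item[(M1)] $F_a$ depends only on the blocks $y_{1,a_1},\dots,y_{k,a_k}$ and is a linear form in each of them.
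\item[(M2)] $F_a(E(z,\rho))=({\otimes}z)_a$ for all $a$, $z$, and $\rho$.
\item[(M3)] If ${\otimes}z$ vanishes on a box $A$, then for every key $\rho$ there is a key $\tilde\rho$ such that $E(z,\rho)$ and $E(0,\tilde\rho)$ agree on the blocks of $A$.
\item[(M4)] There is a vector $v$ such that $\nabla F_a(E(0,\rho))\cdot v>0$ for all $a$ and $\rho$.
\end{enumerate}
Thus $E$ encodes the array ${\otimes}z$ and the $F_a$ decode it. If the array is zero on a box, the blocks of that box cannot reveal whether it is zero everywhere. This is an algebraic analogue of the randomizing polynomials of Ishai and Kushilevitz~\cite{IK}.

Now consider a decision problem whose instances are points of $\R^\nu$. An \emph{embedding} of the system into the problem consists of an open neighborhood $U$ of the origin in $\R^N$, a map $X\colon U\to\R^\nu$, and a vector $u\in\R^\nu$, with the following properties.
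\begin{enumerate}
\item[(E1)] Each coordinate of $X(y)$ is a real-analytic function of at most one block.
\item[(E2)] If $y\in U$ and $F_a(y)<0$ for all $a$, then $X(y)+\omega u$ is a no-instance for all sufficiently small $\omega>0$.
\item[(E3)] If a continuous path $\gamma\colon[0,1]\to U$ has $F_a(\gamma(0))<0<F_a(\gamma(1))$ for some $a$, then for all sufficiently small $\omega>0$, some point $X(\gamma(t))+\omega u$ is a yes-instance.
\end{enumerate}

The next proof follows the plan of Erickson and Seidel~\cite{ES}: it builds one no-instance with many nearby yes-instances, few of which are noticed by any one test. Numbers of very different magnitudes have been used in such arguments before~\cite{DM,Elin}. Here they neutralize tests like $\sum_aF_a^2$, which would otherwise examine the whole array at once. The final count is Nisan's block sensitivity argument~\cite{Nisan}.

\begin{theorem}
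\label{thm:adversary}
If a masked system with parameters $(k,m,D)$ embeds into a problem, then every algebraic decision tree of degree $D$ for that problem has depth at least $\frac13(m/D)^k$.
\end{theorem}

\begin{proof}
Fix a randomized tree. It contains finitely many test polynomials $p$, and every choice below is made for all of them simultaneously. We may assume that $U$ is a cube centered at the origin on which the Taylor series of $X$ converges absolutely to $X$.

We first associate with each test a polynomial that involves at most $D$ blocks. Expand $p(X(y)+\omega u)$ in powers of $\omega$. If every coefficient vanishes identically, then $p$ is zero on all instances we use, and we ignore it. Otherwise, let $g(y)$ be the lowest coefficient that does not. It is a polynomial of degree at most $D$ in the coordinates of $X(y)$. By (E1), each monomial in its Taylor series involves at most $D$ blocks.

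Assign a distinct prime $\pi_\beta$ to each block $\beta$, and let $\Lambda_\varepsilon$ multiply block $\beta$ by $\varepsilon^{\log\pi_\beta}$. A monomial of degree $\mu_\beta$ in each block $\beta$ is then multiplied by $\varepsilon$ to the power $\log\prod_\beta\pi_\beta^{\mu_\beta}$, which we call its weight. Let $p^*$ be the sum of the terms of $g$ of least weight $c$. By unique factorization, all these terms have the same degrees $\mu_\beta$. Thus $p^*$ is a nonzero homogeneous polynomial in at most $D$ blocks. Since the weights are discrete and the series converges absolutely,
\begin{equation}
\label{eq:scale}
\varepsilon^{-c}\,g(\Lambda_\varepsilon y)\longrightarrow p^*(y)\qquad\text{as }\varepsilon\to0^+,
\end{equation}
uniformly on compact sets. Choose a box $A(p)$ whose blocks include all the blocks of $p^*$.

We next choose a direction and a key. Consider the vectors $w$ such that $\nabla F_a(E(0,\rho))\cdot w<0$ for all $a$ and all $\|\rho\|\le1$. They form an open set, which contains $-v$ by (M4). Fix $w$ in this set with $p^*(w)\ne0$ for every $p$, and write
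\[
p^*(y+\eta w)=\sum_e\eta^e\,p_e(y).
\]
Each $p_e$ depends only on the blocks of $A(p)$, and the highest one is the nonzero constant $p^*(w)$. Hence there is a least index $e(p)$ such that $p_{e(p)}(E(0,\rho))$ is not the zero polynomial in $\rho$. Fix a key $\rho$ in the unit ball with $p_{e(p)}(E(0,\rho))\neq0$ for every $p$.

For $a\in[m]^k$, let $y_a(t)=E(z,\rho)$, where each $z_i$ has entry $t$ at position $a_i$ and zeros elsewhere. All these curves start at $E(0,\rho)$, and $F_a(y_a(t))=t^k$ by (M2). Choose $\tau>0$ so small that $p_{e(p)}(y_a(t))\ne0$ for all $p$, all $a$, and all $t\in[0,\tau]$.

Suppose $a\notin A(p)$. Then ${\otimes}z$ vanishes on $A(p)$, so by (M3) the point $y_a(t)$ agrees with some $E(0,\tilde\rho)$ on the blocks of $A(p)$. It follows that $p_e(y_a(t))=0$ for all $e<e(p)$ and all $t$. Therefore, for sufficiently small $\eta>0$,
\begin{equation}
\label{eq:nonzero}
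p^*(y_a(t)+\eta w)\ne0\qquad\text{whenever $a\notin A(p)$ and $0\le t\le\tau$}.
\end{equation}
By the choice of $w$, for sufficiently small $\eta>0$ we also have
\[
F_a(y_a(0)+\eta w)<0<F_a(y_a(\tau)+\eta w)\qquad\text{for all }a.
\]

Fix such an $\eta$, and put $\gamma_a(t)=\Lambda_\varepsilon(y_a(\tau t)+\eta w)$ for $0\le t\le 1$. By (M1), scaling does not change the sign of any $F_a$. Choose $\varepsilon$ so small that every $\gamma_a$ lies in $U$, and that the function $g$ belonging to $p$ has no zero on $\gamma_a$ whenever $a\notin A(p)$. This is possible by \eqref{eq:scale} and \eqref{eq:nonzero}. For sufficiently small $\omega>0$, the value $p(X(\gamma_a(t))+\omega u)$ then has the same sign for all $t$, whenever $a\notin A(p)$.

Choose $\omega$ small enough for (E2) and (E3) as well. The paths $X(\gamma_a(t))+\omega u$ start at a common no-instance $I_0$, and each contains a yes-instance $I_a$. A test $p$ has the same sign at $I_0$ and $I_a$ unless $a\in A(p)$.

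A deterministic tree of depth $T$ makes at most $T$ tests on $I_0$, so it sends all but $TD^k$ of the $m^k$ instances $I_a$ to the same leaf as $I_0$. By averaging, there is an index $a$ such that the randomized tree distinguishes $I_a$ from $I_0$ with probability at most $T(D/m)^k$. This probability must be at least $1/3$.
\end{proof}

For problems that ask for a degeneracy, embeddings are easy to obtain. In particular, the map $X$ need not avoid unwanted degeneracies.

\begin{lemma}
\label{lem:degenerate}
Suppose some nonzero polynomial $\Delta$ vanishes at every yes-instance, and $X$ satisfies \textup{(E1)}. Suppose there are continuous functions $\delta_a$ on an open neighborhood $V$ of $X(0)$ such that every zero of $\delta_a$ is a yes-instance and $\delta_a(X(y))=F_a(y)$ for $y$ near the origin. Then the system embeds into the problem.
\end{lemma}

\begin{proof}
Choose $U$ so that $X(U)\subseteq V$ and the identities hold on $U$. Choose $u$ so that the homogeneous part of $\Delta$ of highest degree is nonzero at $u$. For every $y$, the expression $\Delta(X(y)+\omega u)$ is then a nonzero polynomial in $\omega$, which gives (E2). For a path $\gamma$ as in (E3) and small $\omega$, the path $X(\gamma(t))+\omega u$ stays in $V$, and $\delta_a$ has opposite signs at its ends. So $\delta_a$ vanishes somewhere on it.
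\end{proof}

\section{Polygon overlap}
\label{sec:overlap}

We now construct masked systems with $k=2$, which give quadratic lower bounds. The construction rests on the following identity, which we state in the generality needed in the next section. It is related to Beaver's method for multiplying masked values~\cite{Beaver} and to the hypergraph product of codes~\cite{TZ}.

\begin{lemma}
\label{lem:mask}
Let $G$ and $H$ be real matrices. Given column vectors $z,z'$, a matrix $\Sigma$, and a key consisting of vectors $r,r'$ and a matrix $S$, all of compatible sizes, define
\begin{equation}
\label{eq:mask}
\begin{aligned}
x&=z+Gr, &\qquad Q&=-z\,{r'}\T+G(\Sigma-r\,{r'}\T-S),\\
x'&=z'+Hr', & P&=-r\,{z'}\T+SH\T .
\end{aligned}
\end{equation}
\begin{enumerate}
\item[\textup{(a)}] We have $x\,{x'}\T+GP+QH\T=z\,{z'}\T+G\Sigma H\T$.
\item[\textup{(b)}] Let $A$ index linearly independent rows of $G$, and let $B$ index linearly independent rows of $H$. Suppose $z\,{z'}\T+G\Sigma H\T$ agrees with $G\tilde\Sigma H\T$ on $A\times B$. Then replacing $(z,z',\Sigma)$ by $(0,0,\tilde\Sigma)$, with a suitable new key, leaves unchanged the rows of $x$ and $Q$ indexed by $A$ and the rows of $x'$ and $P\T$ indexed by $B$.
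\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows by expanding the left side. For (b), discard all rows outside $A$ and $B$. Then $G$ has a right inverse $G^+$, and we can write $z=G\zeta$ and $z'=H\zeta'$. The hypothesis says that $\Gamma=\tilde\Sigma-\Sigma-\zeta\,{\zeta'}\T$ satisfies $G\Gamma H\T=0$. Take the new key
\[
\tilde r=r+\zeta,\qquad \tilde r'=r'+\zeta',\qquad \tilde S=S-r\,{\zeta'}\T+G^+G\Gamma .
\]
Then $G\tilde r=x$ and $H\tilde r'=x'$. Also $\tilde SH\T=SH\T-r\,{z'}\T=P$, and
\[
G\bigl(\tilde\Sigma-\tilde r\,(\tilde r')\T-\tilde S\bigr)
=G\bigl(\tilde\Sigma-\zeta\,{\zeta'}\T-\Gamma-r\,{r'}\T-S\bigr)-z\,{r'}\T=Q.\qedhere
\]
\end{proof}

Let $G=H$ be the $m\times D$ Vandermonde matrix $H_{as}=a^{s-1}$, any $D$ rows of which are independent, and let $\Sigma=0$. Block $y_{1,a}$ consists of variables for $x_a$ and for row $a$ of $Q$, together with a \emph{unit variable} $o_a$. Block $y_{2,b}$ consists of variables for $x'_b$ and for column $b$ of $P$, together with a unit variable $o'_b$. The map $E$ sets the unit variables to $1$ and the others according to \eqref{eq:mask}. Define
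\begin{equation}
\label{eq:bilinear}
F_{ab}=x_ax'_b+o_a\sum_{s=1}^DH_{as}P_{sb}+o'_b\sum_{t=1}^DQ_{at}H_{bt}.
\end{equation}
Property (M1) is clear, and Lemma~\ref{lem:mask} gives (M2) and (M3). For (M4), let $v$ be $1$ on the entries of $P$ and $0$ elsewhere. So this is a masked system with parameters $(2,m,D)$.

Equation~\eqref{eq:bilinear} expresses $F_{ab}$ as an inner product $p_a\cdot\ell_b$ in $\R^{2D+1}$, where $p_a$ is a linear function of $y_{1,a}$ and $\ell_b$ is a linear function of $y_{2,b}$. This already gives a bound for Hopcroft's problem. Near-quadratic time bounds for that problem in superconstant dimension have been derived from the orthogonal vectors hypothesis~\cite{Williams,SXY}.

\begin{theorem}
If $d\ge2D+1$, deciding whether one of $n$ red vectors in $\R^d$ is orthogonal to one of $n$ blue vectors requires depth $\Omega(n^2/D^2)$ in degree $D$.
\end{theorem}

\begin{proof}
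We may assume $n\ge D$. Let $m=n$, and let $X(y)$ list the vectors $p_a$ and $\ell_b$, padded with zeros. Let $\delta_{ab}$ be the inner product of red vector $a$ with blue vector $b$, and let $\Delta=\prod\delta_{ab}$. Apply Lemma~\ref{lem:degenerate} and Theorem~\ref{thm:adversary}.
\end{proof}

Here the dimension grows with the degree. We can remove this dependence by writing an inner product of any length as an area in the plane.

\begin{theorem}
\label{thm:overlap}
Polygon overlap requires depth $\Omega(n^2/D^4)$ in degree $D$. It can be solved in depth $O(n^2\log^2n)$ and degree $2$.
\end{theorem}

\begin{proof}
Let $c=4D+2$, and define $\alpha_a=(p_a,-p_a)$ and $\beta_b=(\ell_b,-\ell_b)$ in $\R^c$. Then
\begin{equation}
\label{eq:area}
\sum_{s=1}^c(1+\alpha_{as})(1+\beta_{bs})=c+2F_{ab}.
\end{equation}
Choose $U$ so that all entries of these vectors have absolute value less than $1/(4c)$.

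We build two families of axis-parallel rectangles, indexed by $a,b\in[m]$ and $s\in[c]$. \emph{Post} $(a,s)$ has width $1+\alpha_{as}$, height $3$, and center $(10(2ca+s),0)$. \emph{Bar} $(b,s)$ has width $3$, height $1+\beta_{bs}$, and center $(10s,10b)$. Post $(a,s)$ and a translate of bar $(b,s')$ overlap in area at most $(1+\alpha_{as})(1+\beta_{bs'})$, with equality when their centers coincide. They meet only if their centers differ by less than $3$ in each coordinate.

Translate all the bars by a common vector. Since the original centers lie in $(10\mathbb Z)^2$, all pairs that meet have the same $b$ and the same value of $2ca+s-s'$. Hence at most $c$ pairs meet. If fewer than $c$ do, the total overlap is at most $(c-1)(1+1/(4c))^2<c$. If exactly $c$ do, then their posts occupy $c$ consecutive lattice points, so they have the same $a$, and $s=s'$ in each pair. The total overlap is then at most \eqref{eq:area}, and this value is attained by aligning the centers. Thus the maximum overlap is less than $c$ if every $F_{ab}$ is negative, and greater than $c$ if some $F_{ab}$ is positive.

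We now connect the rectangles by corridors of width $\omega$ along the segments between their centers. We join consecutive posts, consecutive bars in each row, and the first bars of consecutive rows. For small $\omega>0$, this gives two simple orthogonal polygons with $O(mD)$ vertices. Their coordinates, together with $\theta=c$, have the form $X(y)+\omega u$ with $X$ satisfying (E1). The corridors change the maximum overlap by at most their total area, which tends to zero with $\omega$, so (E2) and (E3) hold. Theorem~\ref{thm:adversary} with $m=\Theta(n/D)$ gives the lower bound. (If $m<D$, the bound is trivial.)

For the upper bound, first sort the coordinates of the vertices. This determines numbers $\epsilon_v\in\{0,\pm1\}$ such that the indicator function of each polygon is, almost everywhere, the sum over its vertices $v$ of $\epsilon_v$ times the indicator function of $(-\infty,v_1]\times(-\infty,v_2]$. If the second polygon is translated by $t$, the overlap is therefore
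\[
\sum_{v,w}\epsilon_v\epsilon_w\,\bigl(\min(v_1,w_1+t_1)+M\bigr)\bigl(\min(v_2,w_2+t_2)+M\bigr)
\]
for every large $M$, where $v$ and $w$ range over the vertices of the two polygons. This polynomial in $M$ is constant, so we may set $M=0$.

On each cell of the grid formed by the lines $t_1=v_1-w_1$ and $t_2=v_2-w_2$, the overlap is affine in each of $t_1$ and $t_2$, and on the unbounded cells it is zero. So its maximum occurs at one of the $O(n^4)$ grid vertices. Sorting the differences $v_i-w_i$ takes $O(n^2\log n)$ linear tests and resolves every minimum at every grid vertex. The overlap at each grid vertex, minus $\theta$, is now a known linear form in $\theta$ and the $O(n^2)$ products of two coordinates, with integer coefficients of size $O(n^2)$.

Kane, Lovett, and Moran~\cite{KLM} proved that the signs of $L$ linear forms in $\nu$ variables, with integer coefficients of absolute value at most $W$, can be determined by a linear decision tree of depth $O(\nu\log(\nu W)\log L)$. In our case this is $O(n^2\log^2n)$, and each test has degree at most $2$ in the input.
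\end{proof}

\section{Affine degeneracy}
\label{sec:affine}

We now turn to bounds beyond $n^2$. The system of the previous section has two limitations. It has only quadratically many polynomials, and each of them reads a number of variables that grows with $D$, whereas a degeneracy involves only $d+1$ points. We remove the first limitation by applying Lemma~\ref{lem:mask} recursively, and the second by replacing the Vandermonde matrix with a sparse one. Throughout this section, $k=2^j\ge2$ is fixed, and hidden constants may depend on $k$ and $d$. We set
\[
h=8k^2,\qquad q\ge2^{8k+1},\qquad m=q^k,\qquad D=\lfloor\sqrt q\rfloor .
\]

Given functions $\varphi_1,\dots,\varphi_h\colon[m]\to[q]$ and a nonempty set $I\subseteq[k]$, define a matrix $H_I$ with rows indexed by $[m]^I$ and columns indexed by $[h]\times[q]^I$. For each $p\in[h]$, row $a$ has a $1$ in column $(p,(\varphi_p(a_i))_{i\in I})$. All other entries are zero. Boxes in $[m]^I$ are defined as before. The next lemma is a product version of the expander argument that Siegel~\cite{Siegel} used for hashing. Sparse matrices have also been used to multiply masked values in cryptography~\cite{DIJL}.

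\begin{lemma}
\label{lem:hash}
The functions $\varphi_p$ can be chosen so that, for every $I$, the rows of $H_I$ indexed by any box are linearly independent.
\end{lemma}

\begin{proof}
For $b\in B\subseteq[m]$, say that $b$ \emph{collides} in $B$ at $p$ if $\varphi_p(b)=\varphi_p(b')$ for some other $b'\in B$. Call $b$ \emph{good} in $B$ if it collides at fewer than $8k$ indices $p$. We first show that, with positive probability, random functions give every nonempty set of size at most $D$ a good element.

Suppose $B$ has size $s\le D$ and no good element. Call $(b,p)$ a \emph{repeat} if $\varphi_p(b)=\varphi_p(b')$ for a smaller $b'\in B$. At least half of the colliding pairs $(b,p)$ are repeats, so there are at least $4ks$ repeats. If we reveal the values in increasing order of $b$, each pair is a repeat with conditional probability at most $s/q\le q^{-1/2}$. Thus $B$ has no good element with probability at most $2^{hs}q^{-2ks}$. There are at most $q^{ks}$ sets of size $s$, and $\sum_{s\ge1}(2^h/q^k)^s\le\sum_{s\ge1}4^{-s}<1$.

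Fix such functions, and let $W$ be a nonempty subset of a box in $[m]^I$. We choose $a\in W$ one coordinate at a time. Let $B_i$ be the set of $i$th coordinates of those elements of $W$ that agree with the earlier choices, and let $a_i$ be good in $B_i$. Fewer than $8k|I|\le h$ indices are involved in the collisions of the chosen elements. So there is an index $p$ at which no $a_i$ collides in $B_i$.

If $a'\in W$ first differs from $a$ in coordinate $i$, then $a'_i\in B_i$, and so $\varphi_p(a'_i)\ne\varphi_p(a_i)$. Hence some column has a $1$ in row $a$ and in no other row of $W$. It follows that $W$ is not the support of a linear dependence.
\end{proof}

\begin{theorem}
\label{thm:sparse}
There is a formula $\Phi(\xi_1,\dots,\xi_\lambda)$ with $\lambda<2^{2j^2+5j}$, built by additions and multiplications and using each $\xi_f$ once, with the following property. For every integer $q\ge 2^{8k+1}$, there is a masked system with parameters $(k,m,D)$ and $N=O(q^{2k-1})$ variables, in which every $F_a$ is obtained from $\Phi$ by substituting a variable for each $\xi_f$.
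\end{theorem}

\begin{proof}
Give each block $y_{i,b}$ one unit variable $o_{i,b}$, which $E$ always sets to $1$. Split $[k]$ recursively into halves. For each resulting set $I$, we construct a set $Y_I$ of further variables, divided among the blocks $y_{i,b}$ with $i\in I$. We also construct polynomials $F^I_a$ in $Y_I$ and the unit variables, one for each $a\in[m]^I$, and a polynomial map $E_I(z,\sigma,\rho)$ that assigns values to $Y_I$. Here $z\in(\R^m)^I$, and $\sigma$ is a vector indexed by the columns of $H_I$. We maintain three properties.
\begin{enumerate}
\item[(i)] $F^I_a$ depends only on the blocks $y_{i,a_i}$ with $i\in I$ and is a linear form in each of them.
\item[(ii)] The values $F^I_a(E_I(z,\sigma,\rho))$ form the array ${\otimes}z+H_I\sigma$.
\item[(iii)] If ${\otimes}z+H_I\sigma$ agrees with $H_I\tilde\sigma$ on a box, then for every $\rho$ there is a $\tilde\rho$ such that $E_I(z,\sigma,\rho)$ and $E_I(0,\tilde\sigma,\tilde\rho)$ agree on the blocks of that box.
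\end{enumerate}

If $I=\{i\}$, then $Y_I$ has one variable in each block $y_{i,b}$, and $F^I_b$ is that variable. We set $E_I=z_i+H_I\sigma$, with an empty key. All three properties are immediate.

Now let $I$ have halves $L$ and $R$, and regard arrays indexed by $[m]^I$ as matrices indexed by $[m]^L\times[m]^R$. Then $H_I\sigma=H_L\Sigma H_R\T$, where the entry of $\Sigma$ in row $(p,s)$ and column $(p',t)$ is $\sigma_{(p,s,t)}$ if $p=p'$ and zero otherwise. Apply \eqref{eq:mask} with $G=H_L$ and $H=H_R$ to the vectors ${\otimes}z_L$ and ${\otimes}z_R$ and this matrix $\Sigma$.

The vector $x$ and each column of $Q$ have the form $\kappa\cdot({\otimes}z_L)+H_L\sigma'$, where the scalar $\kappa$ and the vector $\sigma'$ can be read off from \eqref{eq:mask}. After absorbing $\kappa$ into the first vector of $z_L$, we encode each of them by $E_L$, in its own copy of $Y_L$ and with its own key. In the same way, we encode $x'$ and each row of $P$ by $E_R$, in separate copies of $Y_R$. The set $Y_I$ is the union of all these copies. The key of $E_I$ consists of $r$, $r'$, $S$, and the keys of the copies. For $a=(a_L,a_R)$, define
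\begin{align*}
F^I_a={}&F^L_{a_L}[x]\cdot F^R_{a_R}[x']\\
&+\Bigl(\prod_{i\in L}o_{i,a_i}\Bigr)\sum_{s}(H_L)_{a_L,s}\,F^R_{a_R}[\text{row $s$ of }P]\\
&+\Bigl(\prod_{i\in R}o_{i,a_i}\Bigr)\sum_{t}(H_R)_{a_R,t}\,F^L_{a_L}[\text{column $t$ of }Q],
\end{align*}
where the brackets name the copy on which each polynomial is evaluated.

Property (i) holds for each term. Property (ii) follows from (ii) for $L$ and $R$ and Lemma~\ref{lem:mask}(a). For (iii), write the box as $A\times B$. By Lemma~\ref{lem:hash}, we can apply Lemma~\ref{lem:mask}(b) to obtain new values of $r$, $r'$, and $S$ for $E_I(0,\tilde\sigma,\cdot)$. With these values, each copy of $Y_L$ is assigned $E_L(0,\tilde\sigma',\cdot)$ for some $\tilde\sigma'$, and $H_L\tilde\sigma'$ agrees on $A$ with the vector that this copy encoded before. So (iii) for $L$ supplies a key for this copy that leaves its variables in the blocks of $A$ unchanged. The copies of $Y_R$ are handled in the same way. Since the copies have separate keys, (iii) follows for $I$.

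Set $F_a=F^{[k]}_a$ and $E(z,\rho)=E_{[k]}(z,0,\rho)$. Properties (M1)--(M3) follow from (i)--(iii). For (M4), let $v_{\{i\}}$ be $1$ on all of $Y_{\{i\}}$. Let $v_I$ equal $v_R$ on each copy that encodes a row of $P$, and zero elsewhere. Every row of $H_L$ has exactly $h$ ones. By induction, the derivative of $F^I_a$ in direction $v_I$ is $h^{\log_2|I|}$ wherever the unit variables equal $1$.

It remains to count. Passing from two halves of size $l$ to their union multiplies the number of non-unit variables in each block by $1+hq^l$. Each block therefore ends with $O(q^{1+2+\dots+k/2})=O(q^{k-1})$ variables, and $N=O(q^{2k-1})$. Each sum in the definition of $F^I_a$ has exactly $h$ nonzero terms, all with coefficient $1$, so the shape of the formula does not depend on $a$ or $q$. Its number of leaves satisfies $\lambda_1=1$ and
\[
\lambda_{2l}=(2h+2)\lambda_l+2l\le(2h+4)\lambda_l .
\]
Hence $\lambda\le(16k^2+4)^j<2^{2j^2+5j}$.
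\end{proof}

Suppose that these systems embed into the instances of size $n$ of some problem whenever $n\ge CN$, for a constant $C$. For large $n$ we can take $q=\Theta(n^{1/(2k-1)})$, and then $D\ge n^{1/(4k)}$. Theorem~\ref{thm:adversary} shows that trees of degree at most $n^{1/(4k)}$ need depth at least
\begin{equation}
\label{eq:bound}
\tfrac13(m/D)^k\ \ge\ \tfrac13\,q^{(2k-1)k/2}\ =\ \Omega(n^{k/2}).
\end{equation}

\begin{theorem}
\label{thm:affine}
Let $k=2^j\ge 2$ and $d\ge2^{2j^2+5j}$ be fixed. Every algebraic decision tree of degree at most $n^{1/(4k)}$ for affine degeneracy in $\R^d$ has depth $\Omega(n^{k/2})$. In particular, for large $d$, trees of any constant degree have depth $\Omega(n^c)$ with $c=2^{\Omega(\sqrt{\log d})}$.
\end{theorem}

\begin{proof}
Following Valiant~\cite{Valiant}, we write $\Phi$ as a determinant. Represent $\Phi$ by a directed acyclic multigraph with one source and one sink. Each leaf $\xi_f$ is an edge $f$, products are series compositions, and sums are parallel compositions. Then $\Phi$ is the sum, over all paths from source to sink, of the product of the labels on the path.

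Define a $\lambda\times\lambda$ matrix $Z$ by $Z_{ef}=\xi_f$ if edge $f$ begins where edge $e$ ends. Define vectors $s$ and $t$ by $s_f=\xi_f$ if $f$ leaves the source, and $t_e=1$ if $e$ enters the sink. All other entries are zero. Since $Z$ is nilpotent,
\[
\det\begin{pmatrix}\mathrm{Id}-Z&t\\-s\T&0\end{pmatrix}
=s\T(\mathrm{Id}-Z)^{-1}t=\sum_{l\ge0}s\T Z^l\,t=\Phi .
\]
Because $d\ge\lambda+1$, we can extend this matrix by an identity block to size $d\times d$. For $f\le\lambda$, its $f$th column is an affine function $c_f(\xi_f)$ of the single argument $\xi_f$. The other columns are constant.

Let $X(y)$ list the following points: the origin, the constant columns, and the point $c_f(\xi)$ for every $f\le\lambda$ and every variable $\xi$ of the masked system. These are $O(N)$ points; add copies of the origin until there are $n$. Property (E1) holds.

For each $a$, the substitution that turns $\Phi$ into $F_a$ selects one entry of the list for each column. Let $p_1,\dots,p_d$ be the input points in these positions, and let $p_0$ be the first input point. Then $\delta_a=\det(p_1-p_0,\dots,p_d-p_0)$ satisfies $\delta_a(X(y))=F_a(y)$, and every zero of $\delta_a$ is a yes-instance. The product of these determinants over all sets of $d+1$ input points is a nonzero polynomial that vanishes at every yes-instance. Lemma~\ref{lem:degenerate} gives an embedding, and \eqref{eq:bound} gives the bound. For the last statement, take the largest $j$ with $2j^2+5j\le\log_2d$.
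\end{proof}

The same argument, with $X(y)$ consisting of $\lambda$ copies of $y$ and with $\delta_a$ given by $\Phi$ itself, applies to the problem of deciding whether $\Phi$ has a zero on a Cartesian product of $\lambda$ sets of $n$ numbers. This algebraic generalization of $k$\textsc{sum} is studied in~\cite{BCI,CS}. Depth $O(n\log^2n)$ suffices for every fixed linear polynomial~\cite{KLM}, but no single exponent suffices for all fixed polynomials.

\section{Multiple dihedral rotations}
\label{sec:chain}

Finally, we return to chains in three dimensions. A flip at an edge applies the half-turn about that edge's line to the rest of the chain. The order in which several edges are flipped does not affect the result, since a flip carries the later axes along with it. Suppose the flipped edges are $e_1,\dots,e_K$, in order along the chain, and $\Theta_1,\dots,\Theta_K$ are the half-turns about their original lines. Flipping them from last to first shows that everything beyond $e_K$ is moved by $\Theta_1\circ\dots\circ\Theta_K$, while everything before $e_1$ stays fixed.

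Soss, Erickson, and Overmars~\cite{SEO} note that the answers to all single rotation queries can be tabulated in $O(n^3)$ time. For fixed $K$, brute force tabulates the outcomes of all sets of at most $K$ flips with $O(n^{K+2})$ tests of constant degree. We show that the exponent must grow with $K$, even if we only want to know whether the table contains a collision.

\begin{theorem}
\label{thm:chain}
For every $k=2^j\ge2$ there is a constant $K$ such that every algebraic decision tree of degree at most $n^{1/(4k)}$ for $K$-flip collision has depth $\Omega(n^{k/2})$.
\end{theorem}

\begin{proof}
We first evaluate $\Phi$ with half-turns. Translation by $(1,0,0)$ is a product of half-turns about two vertical lines. The rotation $R_\theta$ by angle $\theta$ about the vertical axis is a product of half-turns about the horizontal lines through the origin at angles $\theta/2$ and $0$. If $W$ is the translation by a horizontal vector $w$, then
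\[
(R_\theta\, W\, R_{-\theta})\,(R_{-\theta}\,W\,R_\theta)
\]
is the translation by $(2\cos\theta)\,w$. Taking $\theta=\arccos(\xi/2)$, which is analytic near $\xi=0$, multiplies the translation by $\xi$.

Expand $1+\Phi$ as a sum of monomials, build a translation for each monomial in this way, and compose the results. We obtain lines $\ell_1,\dots,\ell_K$, where $K$ depends only on $k$, whose half-turns compose to the translation by $(1+\Phi,0,0)$. Each line depends analytically on at most one argument of $\Phi$. We write $\ell_i(\xi)$ for the $i$th line when that argument equals $\xi$.

Now we define the chain $X(y)$. Its first edge has endpoints $(0,\pm1,0)$, and its last edge has endpoints $(-1,0,\pm1)$. Between them, for $i=1,\dots,K$ in order, it has one edge on $\ell_i(\xi)$ for each variable $\xi$ of the masked system. Each such edge occupies a fixed parameter interval on its line. We choose these intervals so that all the edges are pairwise disjoint when $y=0$.

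We join each edge to the next through one new vertex, whose position does not depend on $y$. Choosing the new vertices one at a time, outside finitely many planes, makes $X(0)$ a simple chain. Subdividing a connecting edge of $X(0)$ at further fixed vertices raises the number of edges from $O(N)$ to $n$. Property (E1) holds, and every chain close to $X(0)$ is simple.

For each $a$, the substitution that turns $\Phi$ into $F_a$ selects one edge from each of the $K$ groups; for a constant line, select any edge of its group. Flipping these edges in $X(y)$ moves the endpoints of the last edge to $(F_a(y),0,\pm1)$. For any chain near $X(0)$, perform these flips and take the signed volume of the tetrahedron spanned by the first and last edges. A fixed nonzero multiple $\delta_a$ of this volume satisfies $\delta_a(X(y))=F_a(y)$. Since $F_a(0)=0$, flipping $X(0)$ makes the two edges cross at right angles at their midpoints. So for all chains close enough to $X(0)$, the two edges intersect after the flips whenever they are coplanar. Every zero of $\delta_a$ near $X(0)$ is therefore a yes-instance.

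It remains to find $\Delta$. A self-intersecting chain with at least four vertices has four coplanar vertices, so the product of the signed volumes of all quadruples of vertices vanishes on it. Flipping a fixed set of edges is a rational involution on the chains with no edge of length zero. Composing the product with this involution thus gives a nonzero rational function. Let $\Delta$ be the product of the numerators of these functions, over all sets of at most $K$ edges. Lemma~\ref{lem:degenerate} gives an embedding, and \eqref{eq:bound} completes the proof.
\end{proof}

\end{document}
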